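\documentclass[10pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathsf H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\epsilon}
\newcommand{\Def}{\operatorname{Def}}

\title{Fluctuations under upper-tail conditioning for ASEP\\ and for non-integrable tandem queues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
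We consider the asymmetric simple exclusion process (ASEP) and an infinite-dimensional family of zero-range processes, started from the step and conditioned on an atypically large height at one macroscopic point. In general these models have neither a last passage representation nor a known multi-time formula. We prove that the conditioning event has probability $(C+o(1))N^{-1}$ times an explicit exponential, and we describe the conditional multi-point fluctuations in all three regions created by the conditioning. In one region they are given by two independent Brownian bridges, whose variances depend on the model only through its flux and compressibility. In the other two regions and on their boundaries they agree with those of unconditioned Riemann problems, which for ASEP have Tracy-Widom and BBP limits. The proof identifies the conditioned process with a shock run backward in time.
\end{abstract}

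\section{Introduction and main results}

\subsection{Background}

A growth model in the Kardar-Parisi-Zhang (KPZ) class reaches an atypically large height by building a narrow ridge. At the logarithmic scale this is understood for the totally asymmetric exclusion process \cite{Jen,Var,QT} and for the directed landscape \cite{DDV}. For ASEP, Das and Zhu \cite{DZ} computed the upper-tail rate function of the height at the origin.

Fluctuations around the optimal shape have been found for the KPZ fixed point \cite{LW,NZ,LZ,LLY}, and for geodesics and polymers in \cite{BG,GHZ}. For exponential last passage percolation (LPP), Baik, Cordaro and Tripathi \cite{BCT} identified three regions and conjectured the fluctuations in each. Baik and Tripathi \cite{BT} proved the one-point limits in two of the regions and on the boundaries. Flat initial data are treated in \cite{DS}. All these works rely on exact formulas, or on a path representation together with a line ensemble.

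We show that the picture of \cite{BCT,BT} needs none of this structure. We establish it for ASEP with any asymmetry and for a class of tandem queues with state-dependent service rates. To our knowledge, these are the first conditional fluctuation theorems for either class outside the case equivalent to exponential LPP.

\subsection{The models}

A \emph{height function} is a map $h:\Z\to\Z$ whose increments $\eta(y)=h(y)-h(y-1)$ lie in $[0,K]$. We regard $\eta(y)$ as the number of particles at $y$. A jump from $y$ to $y+1$ lowers $h(y)$ by one, and the opposite jump raises it.

\begin{definition}\label{def:models}
We consider two dynamics.
\begin{enumerate}[(a)]
\item \emph{ASEP}: $K=1$. Particles jump right at rate $p$ and left at rate $q$, subject to exclusion. Here $p>q\ge0$.
\item \emph{The zero-range process (ZRP)}: $K=\infty$. A particle jumps from $y$ to $y+1$ at rate $g(\eta(y))$. Here $g(0)=0<g(1)$ and, for some $\tau\in(0,1)$,
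\begin{equation}\label{eq:g}
0\le g(n+1)-g(n)\le\tau\,\bigl(g(n)-g(n-1)\bigr),\qquad n\ge1 .
\end{equation}
We allow one site to hold infinitely many particles. It emits at rate $g(\infty)<\infty$, and $h=-\infty$ to its left.
\end{enumerate}
\end{definition}

The class \eqref{eq:g} was introduced in \cite{BKS}. Its only members known to be exactly solvable are the multiples of $g(n)=1-\tau^n$ and of $g(n)=\mathbf 1_{n\ge1}$.

For each density $\rho\in(0,K)$ there is an invariant product measure. Its marginal $\pi_\rho$ is Bernoulli for ASEP, and $\pi_\rho(n)\propto F(\rho)^n/(g(1)\cdots g(n))$ for the ZRP. Here $F(\rho)$ is the stationary flux, which equals $(p-q)\rho(1-\rho)$ for ASEP. In both cases $F'$ is continuous and strictly decreasing (see \cite{BKS} for the ZRP), and $F'(\infty)=0$ for the ZRP. Let $\chi(\rho)$ be the variance of $\pi_\rho$.

The \emph{wedge} is $w(y)=Ky$ for $y<0$ and $w(y)=0$ for $y\ge0$. Let $\HH_s(y)$ be the height at time $s$ of the process started from $w$. Its typical value at $y=us$ is $sL(u)$, where $L(u)=\inf_\rho(\rho u-F(\rho))$.

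Fix $v\in(F'(K),F'(0))$ and $L(v)<\ell<w(v)$. Let $x=vN+O(1)$ and $k=\ell N+O(1)$ be integers. We condition on
\[
\cE:=\{\HH_N(x)\ge k\}.
\]
The equation $\rho v-F(\rho)=\ell$ has two roots $0<b<a<K$. Put $v_a=F'(a)$ and $v_b=F'(b)$, so that $v_a<v<v_b$.

\begin{definition}
For $y\in\R$ and $s>0$, set
\[
u_a(y,s)=\frac{y-v_as}{v-v_a},\qquad u_b(y,s)=\frac{v_bs-y}{v_b-v}.
\]
The \emph{ridge} is the segment $\{(vs,s):0<s<1\}$. The regions are
\begin{gather*}
U_1=\{u_a>1,\ u_b>1\},\qquad U_3=\{u_a<0\}\cup\{u_b<0\},\\
U_2^a=\{0<u_a<s\wedge1\},\qquad U_2^b=\{0<u_b<s\wedge 1\}.
\end{gather*}
\end{definition}

Thus $U_1$ is the cone with apex $(v,1)$ and velocities between $v_a$ and $v_b$. The set $U_2^a$ is swept out by the characteristics of velocity $v_a$ that leave the ridge, and $u_a$ is the time at which they leave it. The same holds for $b$. These are the regions of \cite{BT}, in space-time coordinates.

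\subsection{Main results}

All three theorems hold for both models of Definition~\ref{def:models}.

\begin{thm}[Sharp upper tail]\label{thm:tail}
There is $C_*\in(0,\infty)$, depending only on the model and on $(v,\ell)$, such that
\[
\PP(\cE)=\frac{C_*+o(1)}{N}\,\exp\left\{-\int_b^a\bigl(k-\rho x+NF(\rho)\bigr)\frac{d\rho}{\chi(\rho)}\right\}.
\]
\end{thm}

Let $B_a,B_b$ be independent standard Brownian bridges, and set
\[
\sigma_a^2=\chi(a)(v-v_a),\qquad \sigma_b^2=\chi(b)(v_b-v).
\]

\begin{thm}[Gaussian fluctuations]\label{thm:gauss}
Conditionally on $\cE$, the following hold jointly, in the sense of finite-dimensional distributions. For $\rho\in\{a,b\}$ and $(y,s)\in U_2^\rho$,
\[
\frac{\HH_{sN}(\lfloor yN\rfloor)-(\rho y-sF(\rho))N}{\sqrt N}\longrightarrow\sigma_\rho B_\rho\bigl(u_\rho(y,s)\bigr).
\]
For $s\in(0,1)$ and $\xi\in\R$,
\[
\frac{\HH_{sN}(\lfloor vsN+\xi\sqrt N\rfloor)-\ell sN}{\sqrt N}\longrightarrow\min\{\sigma_aB_a(s)+a\xi,\ \sigma_bB_b(s)+b\xi\}.
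\]
\end{thm}

For $0\le\rho'<\rho\le K$, let $R^{\rho,\rho'}$ be the \emph{unconditioned} process with $R_0(0)=0$ and independent initial increments, of law $\pi_\rho$ at sites $y\le0$ and $\pi_{\rho'}$ at sites $y>0$. The values $\rho=K$ and $\rho'=0$ mean that $R_0=w$ on that side. Call two sequences of random vectors \emph{close} if they can be coupled so that, with probability tending to one, they differ by at most $N^{1/4}$. This is less than the KPZ scale $N^{1/3}$.

\begin{thm}[Fluctuations in $U_1$, in $U_3$ and on the boundaries]\label{thm:kpz}
Let $(y_j,s_j)$, $1\le j\le n$, depend on $N$. Assume that $s_j/N$ has a finite positive limit and that $y_j/s_j\to u_j\in(F'(K),F'(0))$. Conditionally on $\cE$:
\begin{enumerate}[(a)]
\item If all $u_j\ge v_b$, then $(\HH_{s_j}(y_j))_j$ is close to $(R^{b,0}_{s_j}(y_j))_j$.
\item If all $u_j\le v_a$, then $(\HH_{s_j}(y_j))_j$ is close to $(R^{K,a}_{s_j}(y_j))_j$.
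\item If all $u_j\in[v_a,v_b]$, then $(\HH_{N+s_j}(x+y_j)-k)_j$ is close to $(R^{a,b}_{s_j}(y_j))_j$.
\end{enumerate}
\end{thm}

\begin{cor}[Tracy-Widom and BBP limits for ASEP]\label{cor:asep}
Consider ASEP. Let $\gamma=p-q$, $|u|<\gamma$, $s>0$ and $\varsigma=(\gamma sN)^{1/3}((1-u^2/\gamma^2)/4)^{2/3}$. Put
\[
\Xi_3=\frac{\HH_{sN}(\lfloor usN\rfloor)-sNL(u)}{\varsigma},\qquad
\Xi_1=\frac{\HH_{N+sN}(x+\lfloor usN\rfloor)-k-sNL(u)}{\varsigma}.
\]
Conditionally on $\cE$, the law of $\Xi_3$ tends to $F_{\rm GUE}$ if $u\notin[v_a,v_b]$, and the law of $\Xi_1$ tends to $F_{\rm GUE}$ if $u\in(v_a,v_b)$. If $u\in\{v_a,v_b\}$, both tend to $F_{\rm GOE}^2$, the one-spike BBP distribution with parameter zero.
\end{cor}

Theorem~\ref{thm:kpz} allows displacements of order $N^{2/3}$, so it also transfers the BBP crossover of \cite{AB} for step-Bernoulli data to the conditioned process. We do not compute $C_*$. For general $g$, Theorem~\ref{thm:kpz} reduces the limit laws in $U_1$ and $U_3$ to the unconditioned problem, which we do not address.

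\subsection{Tandem queues}

The ZRP is a line of stations, each working at rate $g(n)$ when it holds $n$ customers. Initially station $0$ has an infinite backlog and the others are empty. Then $-\HH_s(y)$ counts the customers who have left station $y$ by time $s$, and $\cE$ says that a given customer leaves station $x$ late. For $g(n)=\mathbf 1_{n\ge1}$, the departure epochs are the last passage times of exponential LPP, and $\cE$ is the event studied in \cite{BT}. For other $g$ the last passage recursion fails, but our theorems show that a late departure affects the network in the same way.

\subsection{Method of proof and outline of the paper}

We first replace the wedge by random initial data with slopes $a$ and $b$. An exact identity then turns the rare event into a typical shock of the time-reversed dynamics, required to end at one prescribed position and height. These two constraints produce the factor $N^{-1}$. They fix the number of particles in two disjoint intervals of a product measure, which explains why the bridges are independent. On each side of the shock the process is stationary. Restoring the wedge removes the particles, or the holes, beyond the origin, and this creates the Riemann problems in Theorem~\ref{thm:kpz}(a) and (b).

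Several ingredients have earlier sources. The view of a ridge as a reversed shock is due to Jensen and Varadhan \cite{Jen,Var}, and microscopic antishocks for special tilts of ASEP appear in \cite{BSch}. Our identity is a path-level form of that of Rains \cite{Rai}; see also \cite{EJS,LS}. That shock fluctuations come from the initial data was shown in \cite{FF}. Comparing labels with a blocking measure goes back to \cite{FKS,BS,BKS}, and it was used in \cite{ACH} to prove an approximate variational formula for ASEP. The main work here is a local limit theorem for the shock and the passage back to the wedge, which is singular with respect to the random data.

Section~\ref{sec:coupling} collects coupling estimates, and Section~\ref{sec:reversal} proves the identity. The local limit theorem is in Section~\ref{sec:llt}. Section~\ref{sec:cond} proves Theorem~\ref{thm:tail}, and Section~\ref{sec:regions} proves the other results.

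\section{Couplings}\label{sec:coupling}

Throughout, $m=N^{1/10}$, and times are at most $T_*N$ for an arbitrary fixed $T_*$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-n})$ for every $n$. Constants $c,C>0$ may change from line to line.

\subsection{Clocks}

Attach to each $y$ a unit-intensity Poisson process on $[0,\infty)\times[0,\Lambda)$. Its points are \emph{rings}, and their second coordinates are \emph{marks}. For ASEP, $\Lambda=p+q$. A ring lowers $h(y)$ if its mark is below $p$ and raises it otherwise, provided that the result is a height function. For the ZRP, $\Lambda=g(\infty)$, and a ring lowers $h(y)$ if its mark is below $g(\eta(y))$.

This coupling commutes with adding integers and preserves each of the orders $h\le h'$ and $\eta\le\eta'$. We use three further elementary facts.

\emph{Finite speed.} In time $s$, influence travels $n\ge Cs$ sites with probability at most $Ce^{-cn}$. On a bounded time interval there are sites without rings arbitrarily far in both directions, so the initial state and the clocks determine the trajectory.

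\emph{Splicing.} Suppose that two trajectories with the same clocks agree within distance $3$ of a continuous curve $y=\gamma(s)$. Following one to the left of the curve and the other to its right gives a trajectory for these clocks.

\emph{Sorting.} Fix a window and a bound on the number of particles in it. With positive probability, during a unit time there is no ring at either end of the window, and the rings inside push all particles as far right as possible. The resulting configuration in the window is an increasing function of the number of particles.

For an interval $D$, let
\[
f_D(y)=\sup_{z\in D}\{f(z)+w(y-z)\}
\]
be the smallest height function that equals $f$ on $D$. If $D'$ lies to the right of $D$ and touches or adjoins it, then $f_{D\cup D'}=f_D\vee f_{D'}$, and the increments of $f_{D'}$ dominate those of $f_D$.

\subsection{A substitute for the last passage formula}

In LPP, the evolution of a maximum is the maximum of the evolutions. The next lemma controls the failure of this rule. Its conditional form is what makes it usable on rare events.

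Let $h,h^\circ,h'$ use the same clocks, with $\eta\le\eta^\circ\le\eta'$ and $h^\circ\ge h\vee h'$. Define the \emph{defect}
\[
\Def_s=\sup_y\,\bigl(h^\circ_s(y)-h_s(y)\bigr)\bigl(h^\circ_s(y)-h'_s(y)\bigr).
\]
We assume that $h$ is finite. Where $h'=-\infty$ we require $h^\circ=h$, and we omit those sites from the supremum. For an integer $R\ge0$, put $Y^R(d)=\max\{d,\min\{R,(d+R)^+\}\}$.

\begin{lem}\label{lem:defect}
Suppose that $\Def_0\le R$. Then, for all $s$ and $n$,
\[
\PP(\Def_s\ge n\mid h,h')\le C_Re^{-cn},
\]
where the conditioning is on the whole trajectories. Moreover, w.o.p.\ $\Def_s\le\sqrt m$ for all $s\le T_*N$.
\end{lem}

\begin{proof}
Call the particles of $\eta'-\eta$ \emph{discrepancies}. Label them from left to right, so that those at sites up to $y$ have labels up to $d_s(y):=h'_s(y)-h_s(y)$. There is a function $Y_s$ on the range of $d_s$ with $h^\circ_s-h_s=Y_s\circ d_s$. It is nondecreasing and $1$-Lipschitz, it satisfies $Y_s(d)\ge d^+$, and $\Def_s=\sup_dY_s(d)(Y_s(d)-d)$. The hypothesis implies
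\begin{equation}\label{eq:YR}
Y_0\le Y^R .
\end{equation}

For ASEP, fix $\tau\in(q/p,1)$. Consider the functions $\hat Y:\Z\to\Z$ with increments in $\{0,1\}$ that equal $d^+$ for large $|d|$. They are Young diagrams of area $|\hat Y|=\sum_d(\hat Y(d)-d^+)$, and $\hat Y(d)(\hat Y(d)-d)\le|\hat Y|$. Let $\mu$ be the probability measure with weights $\tau^{|\hat Y|}$. Under $\mu$ the area has an exponential tail.

Condition on $(h,h')$. We build a chain $\hat Y_s\ge Y_s$, started from $\mu(\,\cdot\mid\hat Y\ge Y^R)$, whose updates preserve $\mu$. Its law is then at most $C_R\mu$ at all times, which gives the first claim.

For ASEP, $Y$ changes only at a ring at $y$ when both $y$ and $y+1$ hold discrepancies. Such rings affect neither $h$ nor $h'$, so they remain Poisson under the conditioning. They lower $Y(d(y))$ at rate $p$ and raise it at rate $q$, whenever the move is allowed. Let $\hat Y$ use the same rings, together with extra raising rings of rate $\tau p-q$. These updates are reversible for $\mu$ and preserve $Y\le\hat Y$.

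For the ZRP, $Y$ changes only when a discrepancy leaves a site $y$. Just before, write
\[
n=\eta(y),\qquad d=d(y),\qquad l=d-d(y-1)\le\infty,\qquad j=Y(d)-Y(d-l).
\]
The mark of the ring is uniform on $[g(n),g(n+l))$. Hence the new value $Y(d-1)$ is $Y(d)-1$ with probability
\[
\frac{g(n+j)-g(n)}{g(n+l)-g(n)}\ge\frac{1-\tau^j}{1-\tau^l},
\]
and it is $Y(d)$ otherwise. The inequality holds because $\tau^{-i}(g(n+i)-g(n+i-1))$ is nonincreasing in $i$.

At this time, resample $\hat Y$ strictly between $d-l$ and $d$ from $\mu$, given its other values. If $\hat\jmath=\hat Y(d)-\hat Y(d-l)$, then $\hat Y(d-1)=\hat Y(d)-1$ with probability $(1-\tau^{\hat\jmath})/(1-\tau^l)$, a ratio of two Gaussian binomial coefficients. If $Y(d)<\hat Y(d)$, the order at $d-1$ is automatic. If $Y(d)=\hat Y(d)$, then $j\ge\hat\jmath$, and the two updates can be coupled to preserve the order. No other point of the range of $d(\cdot)$ is affected.

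For the second claim, stop when the defect first exceeds $\sqrt m$ at some site. With probability at least $e^{-\Lambda}$, that site has no ring before the next integer time. A union bound over integer times finishes the proof.
\end{proof}

\subsection{The stationary process}

In this subsection $h$ is stationary with density $\rho\in(0,K)$ and $h_0(0)=0$. We have $\EE h_s(y)=\rho y-sF(\rho)$. By \cite{BS} for ASEP and \cite{BKS} for the class \eqref{eq:g},
\begin{equation}\label{eq:char}
\operatorname{Var}h_s(\lfloor F'(\rho)s\rfloor)=O(s^{2/3}).
\end{equation}

\begin{lem}\label{lem:flat}
For each $\eps>0$, w.o.p.\ $|h_s(y)-\rho y+sF(\rho)|\le\eps(s+|y|+m)$ for all $s\le T_*N$ and $|y|\le CN$.
\end{lem}

\begin{proof}
It suffices to treat integer $s$. Let $n=\lceil s+|y|+m\rceil$. Both $h_0$ and $h_s$ have i.i.d.\ increments. So, outside probability $Ce^{-cn}$, each is within $\eps n/8$ of a line of slope $\rho$ on $[-n,n]$. It remains to estimate
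\[
\frac1n\sum_{z=1}^n\bigl(h_s(z)-h_0(z)\bigr)=-\frac1n\int_0^s\sum_{z=1}^nJ_z(\eta_r)\,dr+\frac{\mathcal M}n ,
\]
where $J_z$ is the instantaneous current across $(z,z+1)$. The martingale $\mathcal M$ has unit jumps and total rate at most $\Lambda n$, so $\PP(|\mathcal M|>\eps n^2/8)\le Ce^{-cn^2}$. The $J_z$ are bounded and $1$-dependent, with mean $F(\rho)$. Jensen's inequality in $r$ and stationarity give
\[
\EE\exp\Bigl\{\frac\lambda n\int_0^s\sum_{z=1}^n(J_z-F(\rho))\,dr\Bigr\}\le e^{C\lambda^2n},\qquad\lambda\in\R .
\]
Chebyshev's inequality and a union bound complete the proof.
\end{proof}

\begin{lem}[Domain of dependence]\label{lem:dd}
Let $h^-$ and $h^+$ use the same clocks as $h$ and start from $(h_0)_{(-\infty,0]}$ and $(h_0)_{[0,\infty)}$. For each $\eps>0$, w.o.p., for all $s\le T_*N$,
\[
h_s(y)=h^-_s(y)\ \text{ if }y\le(F'(\rho)-\eps)s-m,\qquad h_s(y)=h^+_s(y)\ \text{ if }y\ge(F'(\rho)+\eps)s+m .
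\]
In particular, if two stationary processes of density $\rho$ use the same clocks and have the same initial increments on a half-line, then w.o.p.\ they differ by a constant in the corresponding region.
\end{lem}

\begin{proof}
Choose $\rho'>\rho$ with $(F(\rho')-F(\rho))/(\rho'-\rho)>F'(\rho)-\eps/2$. Let $h'$ be stationary with density $\rho'$, with $\eta'\ge\eta$ and $h'_0(0)=0$. Then $h^+\le h'$. By Lemma~\ref{lem:flat}, $h-h'\ge cm$ on the right edge of the first region. Since $h-h'$ is nonincreasing in $y$, we get $h-h^+\ge cm$ throughout that region. By Lemma~\ref{lem:defect}, $(h-h^-)(h-h^+)\le\sqrt m$, so $h=h^-$ there. The second region is treated in the same way with $\rho'<\rho$.
\end{proof}

The last lemma is a standard consequence of the coupling method of \cite{Lig,And}.

\begin{lem}\label{lem:sync}
If $\eta,\eta'$ are stationary with the same density, have independent initial states and use the same clocks, then $\delta(s):=\EE|\eta_s(0)-\eta_s'(0)|\to0$.
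\end{lem}

\begin{proof}
Discrepancies are never created, so $\delta$ is nonincreasing and $\delta(s)-\delta(s+1)\to0$. If $\eta_s$ and $\eta'_s$ are not ordered on a window of length $l$, sorting the window annihilates a pair of discrepancies. The number of particles in the window is tight, so the probability that the two are not ordered there tends to zero. On the complementary event, $\sum|\eta_s-\eta_s'|=|\sum(\eta_s-\eta'_s)|$, with sums over the window. The right side has mean $O(\sqrt l)$. Hence $\limsup\delta(s)\le Cl^{-1/2}$ for every $l$.
\end{proof}

\section{Time reversal}\label{sec:reversal}

Set
\[
(\Theta,\beta,\kappa)=\int_b^a\bigl(1,\rho,F(\rho)\bigr)\frac{d\rho}{\chi(\rho)},\qquad\rho_*=\frac\beta\Theta\in(b,a),\qquad Z(x,k)=\frac1Ne^{-\Theta k+\beta x-\kappa N}.
\]
The $\pi_\rho$ form an exponential family, so $\pi_a(n)/\pi_b(n)=e^{\Theta n-\beta}$. Also $\kappa=(p-q)(a-b)$ for ASEP, and $\kappa=F(a)-F(b)$ for the ZRP.

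Let $\nu^{z,j}$ be the law of a height function with $h(z)=j$ and independent increments, of law $\pi_a$ at sites up to $z$ and $\pi_b$ beyond. Write $\nu=\nu^{0,0}$, and let $\PP_\nu$ be the law of the process started from $\nu$.

The \emph{adjoint} dynamics is obtained by reversing the direction of every jump. It is the image of the original dynamics under $h\mapsto-h(-\,\cdot)$. Hence Section~\ref{sec:coupling} applies to it, with maxima replaced by minima. Let $\QQ=\QQ^{x,k}$ be the law under which $h_N\sim\nu^{x,k}$ and $r\mapsto h_{N-r}$ follows the adjoint dynamics. Time is always read in the forward direction.

\begin{prop}\label{prop:rev}
For all integers $x,k$ and every event $\Gamma$ for the trajectory on $[0,N]$,
\[
\PP_\nu\bigl(\Gamma,\ h_N(x)=k\bigr)=NZ(x,k)\,\QQ^{x,k}\bigl(\Gamma,\ h_0(0)=0\bigr).
\]
\end{prop}

\begin{proof}
Keep only the sites $-n<y\le n$ and add reservoirs. For ASEP, particles enter on the left at rate $pa$ and leave there at rate $q(1-a)$. They leave on the right at rate $p(1-b)$ and enter there at rate $qb$. In the adjoint dynamics, $p$ and $q$ are exchanged. For the ZRP, particles enter on the left at rate $F(a)$ and leave freely on the right. In the adjoint dynamics, they enter on the right at rate $F(b)$ and leave freely on the left.

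The weight
\[
\mathbb M(h)=e^{-\Theta h(z)+\beta z}\prod_{y\le z}\pi_a(\eta(y))\prod_{y>z}\pi_b(\eta(y))
\]
does not depend on $z$. Let $r$ and $r^*$ be the jump rates of the two dynamics. We claim that
\[
\mathbb M(h)\,r(h,h')=\mathbb M(h')\,r^*(h',h).
\]
For a jump from $z$ to $z+1$, evaluate $\mathbb M$ with this $z$. The ratio $\mathbb M(h')/\mathbb M(h)$ is $1$ for ASEP and $g(\eta(z))/g(\eta(z+1)+1)$ for the ZRP, as required. Left jumps are the same. For boundary moves, take $z$ in the interior and compare directly.

In every state, the total rate of $r$ exceeds that of $r^*$ by $\kappa$. This is immediate for the ZRP. For ASEP the bulk terms telescope, and the difference is
\[
(p-q)\bigl[(\eta(1-n)-\eta(n))+(a-\eta(1-n))+(\eta(n)-b)\bigr]=\kappa .
\]
Therefore $\mathbb M(h_0)$ times the density of a path equals $e^{-\kappa N}\mathbb M(h_N)$ times the adjoint density of the reversed path. The restriction of $\mathbb M$ to $\{h(z)=j\}$ is $e^{-\Theta j+\beta z}\nu^{z,j}$. This proves the identity in finite volume, and finite speed lets us send $n\to\infty$.
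\end{proof}

With $a=b$, the same computation shows that a stationary adjoint process, read forward, is a stationary process for the original dynamics.

We realize $\QQ$ on a larger space. At time $N$, take i.i.d.\ pairs $\eta_N^a(y)\ge\eta_N^b(y)$ with marginals $\pi_a$ and $\pi_b$. Set $h^a_N(x)=h^b_N(x)=k$ and $h_N=h^a_N\wedge h^b_N$. Run $h^a,h,h^b$ down to time $0$ with common \emph{backward clocks}. Then $h\le h^a\wedge h^b$, and Lemma~\ref{lem:defect} applies, given $(h^a,h^b)$, to
\[
\Def_s=\sup_y(h^a_s-h_s)(h^b_s-h_s),\qquad 0\le s\le N .
\]

We also need forward clocks. Given a trajectory of the original dynamics, its clocks consist of two independent parts. There is one ring at each jump, with a mark uniform among those causing the jump. There is also a Poisson process on the pairs (time, mark) that would have no effect. We generate these from one auxiliary Poisson process and one uniform variable for each backward ring. Applying this rule to $h,h^a,h^b$ with the same auxiliary variables gives forward clocks $\omega,\omega^a,\omega^b$. After time $N$, all three processes use common fresh clocks. The construction has the following properties.
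\begin{enumerate}[(i)]
\item Proposition~\ref{prop:rev} extends to events involving $\omega$.
\item Under $\QQ$, the increments of $h^a$ form a stationary process driven by the Poisson clocks $\omega^a$, and likewise for $b$.
\item The forward clocks at $y$ depend only on the auxiliary variables and on the local increments and jumps. In particular, $\omega=\omega^b$ at $y$ as long as $h=h^b$ at $y-1,y,y+1$.
\end{enumerate}
On this space, $\HH$ denotes the process started from $w$ and driven by $\omega$.

\section{A local limit theorem for the shock}\label{sec:llt}

Let $I=(h^a_0(0),h^b_0(0))$. Let $y_a=\lfloor v_aN\rfloor$ and $y_b=\lfloor v_bN\rfloor$ be the points reached at time $N$ by the two characteristics from the origin. For $u\in[0,1]$, put
\[
\Gamma^a(u)=\frac1{\sqrt N}\sum_{y_a+u(x-y_a)<y\le x}\bigl(a-\eta^a_N(y)\bigr),\qquad
\Gamma^b(u)=\frac1{\sqrt N}\sum_{x<y\le y_b-u(y_b-x)}\bigl(\eta^b_N(y)-b\bigr).
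\]

\subsection{Resampling}

A \emph{pair of blocks} $\cB=(\cB_a,\cB_b)$ consists of the integer points of $NJ_a$ and $NJ_b$, where $J_a\subset(v_a,v)$ and $J_b\subset(v,v_b)$ are fixed compact intervals of positive length. A random variable is \emph{insensitive} to $\cB$ if w.o.p.\ it is unchanged when the pairs $(\eta^a_N(y),\eta^b_N(y))$ in the blocks are resampled. It is \emph{insensitive} if this holds for every $\cB$.

Apply Lemma~\ref{lem:dd} backward and forward from time $N$. For each $\cB$ there is $\eps>0$ such that, w.o.p., resampling
\begin{equation}\label{eq:insens}
\text{changes $h^a$ by a constant on $\{y\le v_as+\eps N\}$, and $h^b$ by a constant on $\{y\ge v_bs-\eps N\}$.}
\end{equation}
In particular, the space-time increments of $h^a$ and $h^b$ within distance $2\sqrt N$ of the origin are insensitive.

\begin{lem}\label{lem:smooth}
Let $X$ take values in $[0,1]$.
\begin{enumerate}[(a)]
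\item If $X$ is insensitive to some $\cB$, then $\QQ[X;I=i]\le CN^{-1}\QQ[X]+O(N^{-10})$. This is uniform in $i\in\Z^2$, $k\in\Z$ and $|x-vN|\le\sqrt N$.
\item Suppose that $X$ is insensitive and that $\phi$ is a bounded Lipschitz function of finitely many values of two functions on $[0,1]$. Then, for fixed $i$,
\[
N\,\QQ\bigl[X\phi(\Gamma^a,\Gamma^b);I=i\bigr]=\frac{\QQ[X]\,\EE\phi(\sigma_aB_a,\sigma_bB_b)}{2\pi\sigma_a\sigma_b}+o(1).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $S_a=\sum_{\cB_a}(\eta^a_N-a)$ and $S_b=\sum_{\cB_b}(\eta^b_N-b)$. We have
\[
h^a_0(0)=\bigl[h^a_0(0)-h^a_N(y_a)\bigr]+k-\sum_{y_a<y\le x}\eta^a_N(y).
\]
So $W_a:=h^a_0(0)+S_a$ is insensitive to $\cB$, by \eqref{eq:insens}. The same holds for $W_b:=h^b_0(0)-S_b$. At the cost of an error $O(N^{-10})$, replace $(X,W_a,W_b)$ by its value after resampling. This value is independent of the original blocks. Given it, the event $I=i$ prescribes the two independent sums $S_a$ and $S_b$. The local limit theorem for i.i.d.\ lattice variables gives (a).

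For (b), let the blocks omit only a fraction $\eps$ of $(y_a,x)$ and $(x,y_b)$. Since $\ell=av-F(a)=bv-F(b)$, the means of $W_a$ and $W_b$ are $O(1)$. By \eqref{eq:char}, their second moments are at most $(C\eps+o(1))N$. The sites outside the blocks contribute $O(\sqrt\eps)$ in $L^2$ to $\Gamma^a$ and $\Gamma^b$. Now condition on everything except the original blocks. Apply the local limit theorem and the convergence of a random walk, conditioned on its endpoint, to a Brownian bridge. The variances of $S_a$ and $S_b$ are $(\sigma_a^2+O(\eps))N$ and $(\sigma_b^2+O(\eps))N$. Let $N\to\infty$ and then $\eps\to0$.
\end{proof}

For a height function $f$, let $\Sigma(f)=\sup_y(f(y)-\rho_*y)$. For $\sigma\ge0$, let $P_\sigma=\{h_0(0)=0,\ \Sigma(h_0)\le\sigma\}$.

\begin{lem}\label{lem:ub}
For $n\ge C(1+\sigma)$, we have $\QQ(P_\sigma,\ |I|_\infty\ge n)\le CN^{-1}e^{-cn}+O(N^{-9})$. Consequently $\QQ(P_\sigma)\le C(1+\sigma)^2/N$. Both bounds are uniform in $\sigma$, $k$ and $|x-vN|\le\sqrt N$.
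\end{lem}

\begin{proof}
On $P_\sigma$, both coordinates of $I$ are nonnegative. Suppose that $I=i=(i_a,i_b)$ and $n=|i|_\infty\ge C(1+\sigma)$. Put $y=\lceil\delta n\rceil$ for a small fixed $\delta$. Let $G_n$ be the event that one of the increments of $h^a_0$ or $h^b_0$ over $[-y,0]$ or $[0,y]$ differs from its mean by more than $\delta y$. Then $\QQ(G_n)\le Ce^{-cn}$.

If $n=i_b$, then on $P_\sigma\setminus G_n$,
\[
h^a_0(y)-h_0(y)\ge(a-\rho_*-\delta)y-\sigma\ge1,\qquad h^b_0(y)-h_0(y)\ge n-\rho_*y-\sigma\ge n/2 .
\]
If $n=i_a$, the same lower bounds $1$ and $n/2$ hold at $-y$, with $a$ and $b$ exchanged. In both cases $\Def_0\ge n/2$. By Lemma~\ref{lem:defect},
\[
\QQ(P_\sigma,\ I=i)\le\QQ(G_n,\ I=i)+Ce^{-cn}\QQ(I=i).
\]
For $n\le\sqrt N$, the event $G_n$ is insensitive, and we apply Lemma~\ref{lem:smooth}(a) to both terms. For larger $n$, the bound $Ce^{-cn}$ suffices. Sum over $i$. The remaining $O((1+\sigma)^2)$ values of $i$ each contribute at most $C/N$.
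\end{proof}

\subsection{The shock forgets its past}

Fix $i\in\Z^2$ and $R$. Put $\bar h^a=h^a-h^a_0(0)+i_a$ and $\bar h^b=h^b-h^b_0(0)+i_b$, so that $(\bar h^a,\bar h^b)=(h^a,h^b)$ on $\{I=i\}$. At a fixed time $T$, set
\[
S^+_T=\bar h^a_T\wedge\bar h^b_T,\qquad S^-_T=\bar h^a_T-Y^R(\bar h^a_T-\bar h^b_T),
\]
and run both down to time $0$ with the backward clocks. By \eqref{eq:YR},
\begin{equation}\label{eq:sand}
S^-_0\le h_0\le S^+_0\qquad\text{on }\{I=i,\ \Def_T\le R\}.
\end{equation}

\begin{lem}\label{lem:coal}
$\sup_{N\ge T}\QQ(S^+_0\ne S^-_0)\to0$ as $T\to\infty$.
\end{lem}

\begin{proof}
For $j\in\Z$, build $S^{j,\pm}$ in the same way from the pair $(h^a,h^b+j)$. Let $X_j(s)=\min\{y:h^a_s(y)-h^b_s(y)\ge j\}$ be the position of the $j$th discrepancy. The \emph{intensity} of a translation-covariant set of labels is the expected number of them at a site. It does not depend on the time at which positions are recorded, because the expected number of labels crossing a bond in a bounded time is finite.

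Call $j$ \emph{open} at time $s$ if $S^{j,+}_s\ne S^{j,-}_s$, and let $\iota(s)\le a-b$ be the intensity of open labels. A label that is not open stays so as $s$ decreases. Call $j$ \emph{$l$-compact} at time $s$ if the two profiles agree at distance $l$ or more from $X_j(s)$, and $\eta^a_s$ has at most $l^2$ particles within distance $l$ of $X_j(s)$.

Given $(h^a,h^b)$, Lemma~\ref{lem:defect} shows that, outside probability $Ce^{-cn}$, the two profiles agree wherever $|h^a_s-h^b_s-j|\ge n$. The laws of $\eta^a_s$ and $\eta^b_s$ are product measures with different means. By the law of large numbers and the Cauchy-Schwarz inequality, the labels that are not $l$-compact therefore have intensity at most some $\delta_l$, where $\delta_l\to0$ uniformly in $s,T,N$.

Sorting the window closes an open $l$-compact label in the next unit of backward time. This has conditional probability at least $c_l>0$. Hence
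\[
\iota(s-1)\le\iota(s)-c_l\,(\iota(s)-\delta_l),
\]
and $\iota(0)\to0$ as $T\to\infty$.

Up to a constant, $S^\pm=S^{j,\pm}$ with $j=h^a_0(0)-h^b_0(0)+i_b-i_a$. At time $0$, this label lies within distance $l$ of the origin with probability $1-o_l(1)$. So the probability that it is open is at most $(2l+1)\iota(0)+o_l(1)$.
\end{proof}

Let $A=\{f:f(0)=0,\ \Sigma(f)\le0\}$ and $s_0=N^{1/5}$. Call a random variable \emph{late} if it depends only on the pairs at time $N$, the backward clocks and auxiliary variables on $[s_0,N]$, and the clocks after time $N$.

\begin{prop}\label{prop:llt}
Let $A'$ be the intersection of $A$ with an event that depends on finitely many sites. There is a constant $c(A')\ge0$, independent of the $O(1)$ terms in $x$ and $k$, such that
\[
N\,\QQ\bigl[X\phi(\Gamma^a,\Gamma^b);\ h_0\in A'\bigr]=c(A')\,\QQ[X]\,\EE\phi(\sigma_aB_a,\sigma_bB_b)+o(1)
\]
for every late insensitive $X\in[0,1]$ and every $\phi$ as in Lemma~\ref{lem:smooth}. Moreover, $c(A)>0$.
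\end{prop}

\begin{proof}
By Lemma~\ref{lem:ub}, it suffices to work on $\{I=i\}$ for finitely many $i$. Fix $i$ and $\eps>0$. We modify the event $\{h_0\in A'\}$ three times. Each modification changes it, within $\{I=i\}$, by a set of measure at most $(\eps+o(1))/N$.

First, keep the constraint $h_0(y)\le\rho_*y$ only for $|y|\le l$. If it fails at some $y>l$, then $\bar h^b_0(y)>\rho_*y$. If it fails at some $y<-l$, then $\bar h^a_0(y)>\rho_*y$. These events have probability at most $Ce^{-c|y|}$, and they are insensitive for $|y|\le\sqrt N$. By Lemma~\ref{lem:smooth}(a), a large $l$ suffices. The event now depends only on $h_0$ in $[-l,l]$.

Second, replace $h_0$ by $S_0^+$. By Lemma~\ref{lem:defect}, $\QQ(I=i,\Def_T>R)\le Ce^{-cR}/N$ for every $T$, and we choose $R$ large. The event that $S^+_0\ne S^-_0$ somewhere in $[-l,l]$ is insensitive, by finite speed. By Lemmas~\ref{lem:coal} and~\ref{lem:smooth}(a) and by \eqref{eq:sand}, a large $T$ suffices.

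Third, at a time $T'>T$, replace $(\eta^a_{T'},\eta^b_{T'})$ by an independent family of i.i.d.\ ordered pairs. Run it with the same backward clocks and construct $S^+$ from it. By Lemma~\ref{lem:sync} and finite speed, the probability that this changes $S^+_0$ on $[-l,l]$ tends to zero as $T'\to\infty$. That event is insensitive, so Lemma~\ref{lem:smooth}(a) applies again.

The resulting event $\hat A_i$ depends only on the new family and on the backward clocks in $[0,T']$. It is insensitive, it is independent of $X$ once $s_0>T'$, and its probability does not depend on $N,x,k$. Apply Lemma~\ref{lem:smooth}(b) to $X\mathbf 1_{\hat A_i}$ and sum over $i$. This gives the formula with the constant $\sum_i\QQ(\hat A_i)/(2\pi\sigma_a\sigma_b)$, up to an arbitrarily small error. Taking $X=\phi=1$ shows that these approximate constants converge, and we call their limit $c(A')$.

It remains to prove that $c(A)>0$. The event $\{I=(0,0)\}$ has measure at least $c/N$. Choose $R$ and then $l$ large. The estimates of the first two steps show that, on at least half of this event,
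\[
h_0(0)\ge-R,\qquad h_0(l)\le l^2,\qquad h_0(y)-\rho_*y<-R\ \text{ for }|y|>l .
\]
Then $h_0(y)-\rho_*y$ attains its maximum at some $z$ for which $(z,h_0(z))$ lies in a fixed finite set. By translation invariance, each of these finitely many possibilities has measure $(c(A)+o(1))/N$.
\end{proof}

\section{The conditioning event}\label{sec:cond}

For a possibly random initial state $f$, independent of the clocks, let $p(f;k)$ be the probability that the height at $(x,N)$ is at least $k$. Sum Proposition~\ref{prop:rev} over the final height and use Lemma~\ref{lem:ub}. For large $N$, all $k$ and all $\sigma\ge0$, this gives
\begin{equation}\label{eq:ub}
\PP_\nu\bigl(\Sigma(h_0)\le\sigma,\ h_N(x)\ge k\bigr)\le C(1+\sigma)^2Z(x,k).
\end{equation}
Since $b<\rho_*<a$, we have $\nu(A)>0$. Let $f^0\sim\nu(\,\cdot\mid A)$. Then $w\le f^0$, so
\begin{equation}\label{eq:ubw}
p(w;k)\le p(f^0;k)\le C_1Z(x,k)\qquad\text{for all }k .
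\end{equation}

The next lemma shows that distant parts of the initial state can be discarded, even on the rare event.

\begin{lem}\label{lem:cut}
Let $D=[z_1,z_2]\ni0$ be fixed. Let $f\sim\nu(\,\cdot\mid A')$, where $A'$ is the intersection of $A$ with an event depending on $[z_1-1,z_2+1]$. Assume that $p(f_D;k)\le C_1Z(x,k)$ for all $k$. Put
\[
\delta=\sum_{z\in\{z_1-1,\,z_2+1\}}\EE\bigl[(1+\sigma_z)^2e^{-\Theta\sigma_z}\bigr],\qquad\sigma_z=\rho_*z-f(z)\ge0 .
\]
Then, for $n\ge n_0$ and large $N$,
\[
0\le p(f;k)-p(f_D;k)\le C\bigl(e^{\Theta n}\delta+e^{-cn}\bigr)Z(x,k),
\]
where $C,c,n_0$ do not depend on $D$ or $A'$.
\end{lem}

\begin{proof}
Let $f_-=f_{(-\infty,z_1-1]}$ and $f_+=f_{[z_2+1,\infty)}$. Put $z=z_2+1$, and condition on $f(z)=j$. The increments of $f$ to the right of $z$ have density at most $1/\nu(A)$ with respect to the product of $\pi_b$. Extend them to the left by independent $\pi_a$ increments, conditioned to stay below the line of slope $\rho_*$ through $(z,j)$. The extension dominates $f_+$, and it exceeds that line by at most $\sigma_z$.

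Apply \eqref{eq:ub}, translated by $(z,j)$, and note that $Z(x-z,k-j)=e^{-\Theta\sigma_z}Z(x,k)$. The left side is symmetric. We obtain
\begin{equation}\label{eq:far}
p(f_\pm;k)\le C\delta Z(x,k)\qquad\text{for all }k .
\end{equation}

Now let $f',f''$ be two adjacent pieces of $f$, with processes $h',h''$. Suppose that at $(x,N)$ the process from $f'\vee f''$ is at least $k$, while $h'=k-j$ and $h''<k-n$. Then the defect is at least $jn$. By the conditional bound in Lemma~\ref{lem:defect},
\[
p(f'\vee f'';k)-p(f';k)\le p(f'';k-n)+\sum_{j\ge1}Ce^{-cjn}\,p(f';k-j).
\]
We have $Z(x,k-j)=e^{\Theta j}Z(x,k)$, so the series converges for $n\ge n_0$. Take first $(f',f'')=(f_D,f_-)$ and use \eqref{eq:far}. Since $\delta$ is bounded, the choice $n=n_0$ also shows that $p(f_D\vee f_-;k)\le CZ(x,k)$ for all $k$. Then take $(f',f'')=(f_D\vee f_-,f_+)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
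For large $M$, define $A_M\subset A$ and $D$ as follows. For ASEP, require $f=w$ on $[-M-1,M+1]$, and take $D=[-M,M]$. For the ZRP, require $f(-1)=-M$ and $f(M+1)=0$, and take $D=[0,M]$. Let $f^M\sim\nu(\,\cdot\mid A_M)$.

In both cases $f^M_D=w$, and $\delta\to0$ as $M\to\infty$. By Lemma~\ref{lem:cut} and \eqref{eq:ubw},
\begin{equation}\label{eq:approx}
\lim_{M\to\infty}\limsup_{N\to\infty}\frac{p(f^M;k)-p(w;k)}{Z(x,k)}=0 .
\end{equation}
Propositions~\ref{prop:rev} and~\ref{prop:llt}, with Lemma~\ref{lem:ub} for dominated convergence, give
\[
\frac{p(f^M;k)}{Z(x,k)}=\frac1{\nu(A_M)}\sum_{j\ge0}e^{-\Theta j}\,N\,\QQ^{x,k+j}(h_0\in A_M)\longrightarrow\frac{c(A_M)}{\nu(A_M)(1-e^{-\Theta})} .
\]
Hence $p(w;k)/Z(x,k)$ has a finite limit $C_*$, which does not depend on the $O(1)$ terms in $x$ and $k$.

To see that $C_*>0$, note that $p(f^0;k)\ge cZ(x,k)$ because $c(A)>0$. Apply Lemma~\ref{lem:cut} to $f^0$ with $D=[-M,M]$. Its hypothesis holds by \eqref{eq:ubw}, and $\delta\to0$ as $M\to\infty$ by the law of large numbers. So $p(f^0_D;k)\ge cZ(x,k)/2$ for some fixed $M$. Since $f^0_D\le w(\cdot+M)+\lceil\rho_*M\rceil$, we get
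\[
\PP\bigl(\HH_N(x+M)\ge k-\lceil\rho_*M\rceil\bigr)\ge cZ(x,k)/2 .
\]
Therefore $C_*>0$.
\end{proof}

Since $w\le f^M$, the event $\cE$ is contained in the corresponding event for $f^M$. So \eqref{eq:approx} and $C_*>0$ have the following consequence. They also show that $c(A_M)>0$.

\begin{cor}\label{cor:tv}
Mix the laws of $\omega$ under $\QQ^{x,k+j}(\,\cdot\mid h_0\in A_M)$, $j\ge0$, with weights $(1-e^{-\Theta})e^{-\Theta j}$. The total variation distance between this mixture and the law of the clocks given $\cE$ tends to zero as $N\to\infty$ and then $M\to\infty$.
\end{cor}

\section{Fluctuations in the three regions}\label{sec:regions}

By Corollary~\ref{cor:tv}, it suffices to prove Theorems~\ref{thm:gauss} and~\ref{thm:kpz} for $\HH$ under
\[
\QQ_M:=\QQ^{x,k}(\,\cdot\mid h_0\in A_M),
\]
with $M$ fixed. The event conditioned on has measure of order $1/N$. So whatever holds w.o.p.\ under $\QQ$ does so under $\QQ_M$. By Lemma~\ref{lem:ub}, $I$ is tight under $\QQ_M$.

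\subsection{Restoring the wedge}

Let $z_-=\lfloor F'(K)s_0\rfloor$ and $z_+=\lceil F'(0)s_0\rceil$. For the ZRP, $z_-=0$. Let $\tilde h^a$ start at time $s_0$ from $(h^a_{s_0})_{[z_-,\infty)}$ and use the clocks $\omega^a$. Let $\tilde h^b$ start at time $s_0$ from $(h^b_{s_0})_{(-\infty,z_+]}$ and use $\omega^b$. By Lemma~\ref{lem:dd}, for each $\eps>0$, w.o.p.\ for all $s\ge s_0$,
\begin{equation}\label{eq:tilde}
\tilde h^a=h^a\ \text{ on }\{y\ge(v_a+\eps)s\},\qquad\tilde h^b=h^b\ \text{ on }\{y\le(v_b-\eps)s\}.
\end{equation}

Let $\gamma_b(s)=(v+\eps)s$ for $s\le N$, continued with slope $v_b+\eps$ afterwards. Let $\gamma_a(s)=(v-\eps)s$ for $s\le N$, continued with slope $v_a-\eps$.

\begin{lem}\label{lem:splice}
For small $\eps>0$, with $\QQ_M$-probability tending to one, the following hold for all $s\in[s_0,T_*N]$.
\begin{enumerate}[(a)]
\item $h=h^a$ for $y\le\gamma_a(s)+5$, and $h=h^b$ for $y\ge\gamma_b(s)-5$.
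\item $\HH$ is within $Cs_0$ of $\tilde h^a$ for $y\le(v_a+\eps)s$, of $\tilde h^b$ for $y\ge(v_b-\eps)s$, and of $h$ in between.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $|I|_\infty\le m$. For $s\le N$, Lemma~\ref{lem:flat} and monotonicity in $y$ give $h^a-h^b\ge cs_0$ on $\{y\ge\gamma_b(s)-5\}$. Since $\Def_s\le\sqrt m$, we have $h=h^b$ there. For $s>N$, use $(h^b_N)_{[x,\infty)}\le h_N\le h^b_N$ and Lemma~\ref{lem:dd}. The left side is symmetric, and (a) follows.

For small $\eps$ we have $\gamma_b(s)+5\le(v_b-\eps)s$ on $[s_0,T_*N]$. By (a) and \eqref{eq:tilde}, $h=\tilde h^b$ for $\gamma_b(s)-5\le y\le(v_b-\eps)s$. By (a) and property (iii) of the forward clocks, $\omega=\omega^b$ for $y\ge\gamma_b(s)-4$. The same statements hold on the left. Splicing $\tilde h^a,h,\tilde h^b$ along $\gamma_a$ and $\gamma_b$ therefore gives a trajectory $\tilde h$ for the clocks $\omega$. It starts at time $s_0$ from $(h_{s_0})_{[z_-,z_+]}$.

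By Lemma~\ref{lem:flat}, $h_{s_0}(z_\pm)=O(s_0)$, so $\tilde h_{s_0}$ is within $Cs_0$ of $w$. Also $w+\HH_{s_0}(0)\le\HH_{s_0}\le w$, and w.o.p.\ there are at most $Cs_0$ backward and auxiliary rings at site $0$ before time $s_0$. Thus $|\tilde h-\HH|\le Cs_0$ at time $s_0$. Monotonicity preserves this bound, which proves (b).
\end{proof}

\subsection{Region $U_2$ and the ridge}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
All the points in the theorem lie in the middle region of Lemma~\ref{lem:splice}(b) for small $\eps$, so we may replace $\HH$ by $h$. In $U_2^\rho$ we have $h=h^\rho$, by Lemma~\ref{lem:splice}(a). Near the ridge, $h=h^a\wedge h^b+O(\sqrt m)$ by Lemma~\ref{lem:defect}.

Let $(y,s)$ be one of the unscaled points at which $h^b$ is needed, and let $y'=\lfloor y+v_b(N-s)\rfloor$. Write
\[
h^b_s(y)=h^b_N(y')+b(y-y')-(s-N)F(b)+e .
\]
By \eqref{eq:char}, $e/\sqrt N\to0$ in $\QQ$-probability. Choose a pair of blocks at macroscopic distance from $y'$. Applying Lemma~\ref{lem:dd} to one block at a time shows that $e$ is insensitive to this pair. By Lemma~\ref{lem:smooth}(a) and the tightness of $I$, we get $e/\sqrt N\to0$ in $\QQ_M$-probability as well.

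Since $k-bx=-NF(b)+O(1)$, it follows that
\[
h^b_s(y)=by-sF(b)+\sqrt N\,\Gamma^b\bigl(u_b(\bar y,\bar s)\bigr)+o(\sqrt N)
\]
in $\QQ_M$-probability, where $(\bar y,\bar s)=\lim(y,s)/N$. Here the displacement $\xi\sqrt N$ of a point near the ridge changes $\Gamma^b$ by $o(1)$, again by Lemma~\ref{lem:smooth}(a). The same expansion holds for $a$.

By Proposition~\ref{prop:llt} with $X=1$, the finite-dimensional laws of $(\Gamma^a,\Gamma^b)$ under $\QQ_M$ converge to those of $(\sigma_aB_a,\sigma_bB_b)$. On the ridge, $u_a=u_b=\bar s$. This proves both limits jointly.
\end{proof}

\subsection{Regions $U_1$ and $U_3$ and the boundaries}

Proposition~\ref{prop:llt} applies to any sequence of indicator functions. Hence, if a random vector $V$ is late and insensitive, its laws under $\QQ_M$ and $\QQ$ have total variation distance tending to zero. It remains to find a suitable $V$ in each case.

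\begin{proof}[Proof of Theorem~\ref{thm:kpz}]
(a) Let $V=(\tilde h^b_{s_j}(y_j)-h^b_{s_0}(z_+))_j$, which is late. By Lemmas~\ref{lem:splice}(b) and~\ref{lem:flat}, $V$ is within $Cs_0$ of $(\HH_{s_j}(y_j))_j$ with $\QQ_M$-probability tending to one.

We check that $V$ is insensitive. By \eqref{eq:insens}, resampling changes $h^b$ by a constant on $\{y\ge v_bs-\eps N\}$. It therefore leaves $\omega^b$ unchanged in the interior of this region. Near the line $y=v_bs-\eps N/2$ we have $\tilde h^b=h^b$, both before and after resampling, by \eqref{eq:tilde}. By splicing, $\tilde h^b$ changes by the same constant to the right of this line, where the points $(y_j,s_j)$ lie.

Now work under $\QQ$ and normalize $h^b_0(0)=0$. The process started at time $0$ from $(h^b_0)_{(-\infty,0]}$ with the clocks $\omega^b$ has the law of $R^{b,0}$. At time $s_0$, w.o.p., both this process and $\tilde h^b$ equal $h^b$ on $\{y\le-Cs_0\}$. To the right of $-Cs_0$ both are $O(s_0)$, by Lemma~\ref{lem:flat} and monotonicity in $y$. So they stay within $Cs_0$ of each other at all later times. Since $s_0=o(N^{1/4})$, this proves (a).

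(b) Exchange left and right, and use $V=(\tilde h^a_{s_j}(y_j)-h^a_{s_0}(z_-))_j$. In the last step, both processes equal $h^a$ on $\{y\ge Cs_0\}$ at time $s_0$. To the left of $Cs_0$, both are within $O(s_0)$ of $w$.

(c) Let $V=(h_{N+s_j}(x+y_j)-k)_j$. It is late, and under $\QQ$ it has exactly the law of $(R^{a,b}_{s_j}(y_j))_j$. Its points lie in the middle region of Lemma~\ref{lem:splice}(b), so it approximates the vector in the theorem to within $Cs_0$.

To check insensitivity, first resample $\cB_b$. For some $\eps>0$, this leaves $h_N$ and $h^b_N$ unchanged on $(-\infty,x+\eps N]$. Consider the line $y=x+v_b(s-N)+\eps N/2$, $s\ge N$. By Lemma~\ref{lem:dd}, w.o.p.\ $h^b$ is unchanged near this line, and $h=h^b$ there both before and after resampling. By splicing, $h$ is unchanged to the left of the line, where the points lie. The block $\cB_a$ is treated symmetrically.
\end{proof}

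\begin{proof}[Proof of Corollary~\ref{cor:asep}]
We use the following theorem of Tracy and Widom \cite{TW1,TW2}; for $q=0$, see \cite{BC}. For $0<\rho\le1$ and $|u|<\gamma$, the law of
\[
\bigl(R^{\rho,0}_{sN}(\lfloor usN\rfloor)-sNL(u)\bigr)/\varsigma
\]
tends to $F_{\rm GUE}$ if $u>F'(\rho)$, and to $F_{\rm GOE}^2$ if $u=F'(\rho)$. The symmetry $h(y)\mapsto h(-y)+y$ gives the same statement for $R^{1,\rho}$, with $u<F'(\rho)$ and $u=F'(\rho)$. Together with Theorem~\ref{thm:kpz}(a) and (b), this settles $\Xi_3$.

For $\Xi_1$, couple the initial states so that $R^{a,b}_0=R^{a,0}_0\vee R^{1,b}_0$, and let $u\in(v_a,v_b]$. At the point considered, $R^{a,0}\ge R^{1,0}$, and the two have the same limit law. Hence they differ by $o(N^{1/3})$ in probability. Since $R^{1,b}\ge R^{1,0}$, Lemma~\ref{lem:defect} gives $R^{a,b}=R^{1,b}+o(N^{1/3})$ in probability. The claim now follows from Theorem~\ref{thm:kpz}(c). The case $u=v_a$ is symmetric.
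\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AB} A. Aggarwal and A. Borodin. Phase transitions in the ASEP and stochastic six-vertex model. \emph{Ann. Probab.} 47 (2019).
\bibitem{ACH} A. Aggarwal, I. Corwin and M. Hegde. KPZ fixed point convergence of the ASEP and stochastic six-vertex models. arXiv:2412.18117.
\bibitem{And} E. Andjel. Invariant measures for the zero range process. \emph{Ann. Probab.} 10 (1982).
\bibitem{BCT} J. Baik, D. Cordaro and T. Tripathi. Conditional exponential directed last passage percolation under a one-point upper large deviation event. arXiv:2508.04954.
\bibitem{BT} J. Baik and T. Tripathi. One-point fluctuations for exponential last passage percolation under upper-tail conditioning. arXiv:2608.20552.
\bibitem{BKS} M. Bal\'azs, J. Komj\'athy and T. Sepp\"al\"ainen. Microscopic concavity and fluctuation bounds in a class of deposition processes. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 48 (2012).
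\bibitem{BS} M. Bal\'azs and T. Sepp\"al\"ainen. Order of current variance and diffusivity in the asymmetric simple exclusion process. \emph{Ann. of Math.} 171 (2010).
\bibitem{BG} R. Basu and S. Ganguly. Connecting eigenvalue rigidity with polymer geometry: diffusive transversal fluctuations under large deviation. arXiv:1902.09510.
\bibitem{BSch} V. Belitsky and G. Sch\"utz. Microscopic structure of shocks and antishocks in the ASEP conditioned on low current. \emph{J. Stat. Phys.} 152 (2013).
\bibitem{BC} G. Ben Arous and I. Corwin. Current fluctuations for TASEP: a proof of the Pr\"ahofer-Spohn conjecture. \emph{Ann. Probab.} 39 (2011).
\bibitem{DS} R. Dadlani and S. Sun. Conditional flat exponential directed last passage percolation under a one-point upper large deviation event. arXiv:2610.09018.
\bibitem{DDV} S. Das, D. Dauvergne and B. Vir\'ag. Upper tail large deviations of the directed landscape. arXiv:2405.14924.
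\bibitem{DZ} S. Das and W. Zhu. Upper-tail large deviation principle for the ASEP. \emph{Electron. J. Probab.} 27 (2022).
\bibitem{EJS} E. Emrah, C. Janjigian and T. Sepp\"al\"ainen. Right-tail moderate deviations in the exponential last-passage percolation. arXiv:2004.04285.
\bibitem{FF} P. A. Ferrari and L. R. G. Fontes. Shock fluctuations in the asymmetric simple exclusion process. \emph{Probab. Theory Related Fields} 99 (1994).
\bibitem{FKS} P. A. Ferrari, C. Kipnis and E. Saada. Microscopic structure of travelling waves in the asymmetric simple exclusion process. \emph{Ann. Probab.} 19 (1991).
\bibitem{GHZ} S. Ganguly, M. Hegde and L. Zhang. Brownian bridge limit of path measures in the upper tail of KPZ models. arXiv:2311.12009.
\bibitem{Jen} L. Jensen. \emph{Large deviations of the asymmetric simple exclusion process in one dimension.} PhD thesis, New York University, 2000.
\bibitem{LS} B. Landon and P. Sosoe. Tail estimates for the stationary stochastic six vertex model and ASEP. arXiv:2308.16812.
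\bibitem{Lig} T. Liggett. Coupling the simple exclusion process. \emph{Ann. Probab.} 4 (1976).
\bibitem{LLY} Y. Liu, Z. Liu and H. Ying. Edge behavior of the KPZ fixed point under upper-tail conditioning. arXiv:2611.22770.
\bibitem{LW} Z. Liu and Y. Wang. A conditional scaling limit of the KPZ fixed point with height tending to infinity at one location. \emph{Electron. J. Probab.} 29 (2024).
\bibitem{LZ} Z. Liu and R. Zhang. An upper tail field of the KPZ fixed point. \emph{Comm. Math. Phys.} (2025).
\bibitem{NZ} R. Nissim and R. Zhang. Edgeworth-type expansion for the one-point distribution of the KPZ fixed point with a large height at a prior location. arXiv:2210.04999.
\bibitem{QT} J. Quastel and L.-C. Tsai. Hydrodynamic large deviations of TASEP. arXiv:2104.04444.
\bibitem{Rai} E. Rains. A mean identity for longest increasing subsequence problems. arXiv:math/0004082.
\bibitem{TW1} C. Tracy and H. Widom. Total current fluctuations in the asymmetric simple exclusion process. \emph{J. Math. Phys.} 50 (2009).
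\bibitem{TW2} C. Tracy and H. Widom. On ASEP with step Bernoulli initial condition. \emph{J. Stat. Phys.} 137 (2009).
\bibitem{Var} S. R. S. Varadhan. Large deviations for the asymmetric simple exclusion process. \emph{Adv. Stud. Pure Math.} 39 (2004).
\end{thebibliography}

\end{document}
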